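# Entropy and eigenvalues of steady states of semiclassical Lindblad equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the leading asymptotics of the von Neumann entropy of steady states of semiclassical Lindblad equations, when the classical limit is dissipative and hyperbolic and the jump operators separate points of phase space. For a single attractor the entropy is $(D/2+o(1))\log(1/h)$, where $D$ is the dimension of the Sinai–Ruelle–Bowen measure, and the eigenvalues obey a fractal Weyl law. For general dissipative dynamics, the Kaplan–Yorke dimension gives a sharp upper bound.

## 1. Introduction and statement of results

A basic model of quantum optics is the driven and damped Kerr oscillator,
$$h\partial_t\rho=-i[P,\rho]+a\rho a^*-\tfrac12(a^*a\rho+\rho a^*a)\quad\text{on }L^2(\mathbb R),$$
where
$$a=(x+ihD_x)/\sqrt2,\qquad P=\omega a^*a+g(a^*)^2a^2+f(t)a^*+\overline{f(t)}a .$$
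The unknown $\rho$ is a state, that is, a nonnegative operator of trace one. Its entropy is $S(\rho)=-\operatorname{Tr}\rho\log\rho$.

When $g=0$, solutions approach a coherent state, which has entropy zero and lives within $\mathcal O(h^{1/2})$ of a point of phase space. When $g\ne0$ and $f$ is periodic, the classical motion may settle on a strange attractor. Since the works of Graham [9] and Dittrich and Graham [5], the steady state of such a system has been pictured as the classical attractor, blurred on the scale $h^{1/2}$. The role of the information dimension in this picture is discussed in [4], and the corresponding picture for classical noise in [22].

This suggests that the entropy should be a dimension multiplied by $\frac12\log(1/h)$. Griffith, Rufo, Chesi and Ribeiro [10] observed a law of this type numerically for a dissipative Bose–Hubbard trimer, with an effective dimension read off from the Husimi function of the state. The problem considered here is to prove such a law, and to identify the dimension in classical terms.

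On the rigorous side, Hernández, Ranard and Riedel [11], Galkowski and Zworski [8], and Li [20] showed that the Lindblad evolution of suitable initial states follows a Fokker–Planck equation for times as long as a negative power of $h$. For classical diffusions with small noise, the weak convergence of stationary measures to Sinai–Ruelle–Bowen (SRB) measures is due to Kifer [14], see also [27]. These results do not describe the eigenvalues of a steady state. We know of no earlier proof of the entropy law for a chaotic dissipative system.

We shall study the general Lindblad equation [21] on $L^2(\mathbb R^n)$, $n\ge1$,
$$\partial_t\rho=\mathcal L\rho:=-\frac ih[P,\rho]+\frac1h\sum_{j=1}^d\Big(L_j\rho L_j^*-\frac12L_j^*L_j\rho-\frac12\rho L_j^*L_j\Big).\tag{1.1}$$
Here
$$P=\operatorname{Op}(p+hp'),\qquad L_j=\operatorname{Op}(\ell_j+h\ell_j'),$$
and $\operatorname{Op}$ is the semiclassical Weyl quantization. The symbols are smooth functions of $t$ and $X=(x,\xi)\in\mathbb R^{2n}$, of period $1$ in $t$, and $p,p'$ are real. Only $p'$ and $\ell'_j$ may depend on $h$. Each derivative of each symbol is $\mathcal O(\langle X\rangle^{N_0})$, uniformly in $h$, for a fixed $N_0$.

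Write $\ell_j=b_j+ic_j$, and let $H_b$ denote the Hamilton vector field of $b$. The classical limit of (1.1) is the vector field
$$v=H_p+\sum_j(c_jH_{b_j}-b_jH_{c_j}).\tag{1.2}$$
Let $\varphi_t$ be its flow from time $0$ to time $t$, and let $F=\varphi_1$. Our first assumption is dissipativity.

**(A1)** The flow exists for all $t\ge0$, and there is a compact set $\mathcal A=F(\mathcal A)$ which attracts every bounded set under iteration of $F$.

By a *steady state* we mean a trace norm continuous, $1$-periodic family of states $\rho_t=\rho_t(h)$ such that
$$\frac d{dt}\operatorname{Tr}(\rho_tA_t)=\operatorname{Tr}\big(\rho_t(\partial_t+\mathcal L^*)A_t\big)\tag{1.3}$$
for every smooth family $A_t$ of operators with Schwartz class kernels, and such that
$$\operatorname{Tr}\big(\rho_0(|x|^2+|hD_x|^2)\big)=\mathcal O(1).\tag{1.4}$$
Uniqueness is not assumed. Let $s_1\ge s_2\ge\dots$ be the eigenvalues of $\rho_0$. The Husimi measure of $\rho_0$ is the probability measure
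$$d\nu_h(Z)=(2\pi h)^{-n}(\rho_0e_Z,e_Z)\,dZ,$$
where $e_Z$ is the standard normalized coherent state at $Z\in\mathbb R^{2n}$.

The next assumption says that the environment distinguishes the points of the attracting set.

**(A2)** For each $t$, the map $(\ell_1,\dots,\ell_d)(t,\cdot):\mathbb R^{2n}\to\mathbb C^d$ is injective on $\varphi_t(\mathcal A)$, and its differential is injective at every point of this set.

The last assumption is Smale's Axiom A with no cycles.

**(A3)** Either the chain recurrent set of $F$ is hyperbolic, or the symbols and $\rho_t$ are independent of $t$ and the chain recurrent set of the flow is hyperbolic, with hyperbolic equilibria allowed.

We call the second alternative the flow case. Under (A3), the chain recurrent set is a finite disjoint union of transitive basic sets. Let $\Lambda_1,\dots,\Lambda_q$ be those which are attractors. Each $\Lambda_i$ carries an ergodic SRB measure $\mu_i$, see [2], [3]. The limit
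$$D_i=\lim_{r\to0}\frac{\log\mu_i(B(X,r))}{\log r}\tag{1.5}$$
exists and is constant $\mu_i$-almost everywhere, as we recall in Subsection 2.4. This number is the information dimension of $\mu_i$. It equals $0$ for a stable equilibrium and $1$ for a limit cycle.

**Example.** In a driven Bose–Hubbard system, $P$ is the sum of a linear driving term and a polynomial commuting with $|x|^2+|hD_x|^2$, and $\ell_j=\gamma_j(x_j+i\xi_j)$ with $\gamma_j>0$, $1\le j\le n$. Then (A2) holds, and (A1) follows from $v(|X|^2)\le C-|X|^2/C$. Whether (A3) holds depends on the parameters.

Fix neighborhoods of the $\Lambda_i$ with disjoint closures, and let $w_i(h)$ be their $\nu_h$-measures. Our main result is as follows.

**Theorem 1.1.** *Assume (A1), (A2) and (A3), and let $\rho_t$ be a steady state. As $h\to0$, we have $\sum_iw_i(h)\to1$, and $\nu_h-\sum_iw_i(h)\mu_i\to0$ weakly. For every $\beta>0$ with $2\beta\notin\{D_1,\dots,D_q\}$,*
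$$\sum_{k\le h^{-\beta}}s_k=\sum_{i:\,D_i<2\beta}w_i(h)+o(1).\tag{1.6}$$
*Moreover,*
$$S(\rho_0)=\Big(\frac12\sum_{i=1}^qw_i(h)D_i+o(1)\Big)\log\frac1h.\tag{1.7}$$

With one attractor, the answer involves only the classical dynamics.

**Corollary 1.2.** *Assume in addition that there is just one attractor, with SRB measure $\mu$ of dimension $D$. Then $\nu_h\to\mu$ and*
$$S(\rho_0)=\Big(\frac D2+o(1)\Big)\log\frac1h .$$
*For each $\theta\in(0,1)$, the least $k$ with $s_1+\dots+s_k\ge\theta$ is $h^{-D/2+o(1)}$. If the stable bundle has dimension one, then*
$$D=2n-1+\frac{\lambda_1+\dots+\lambda_{2n-1}}{|\lambda_{2n}|},\tag{1.8}$$
*where $\lambda_1\ge\dots\ge\lambda_{2n}$ are the Lyapunov exponents of $\mu$.*

An upper bound of the form (1.8) holds without (A2) or (A3). For an $F$-invariant probability measure $\nu$ on $\mathcal A$, with Lyapunov exponents $\lambda_i(X)$, set
$$D_{KY}(\nu)=\inf_{\tau>0}\int\sum_{i=1}^{2n}\Big(1+\frac{\lambda_i(X)}\tau\Big)_+d\nu(X).$$
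For ergodic $\nu$ this is the Kaplan–Yorke dimension [12]. It equals $j+(\lambda_1+\dots+\lambda_j)/|\lambda_{j+1}|$, where $j\ge0$ is the largest index with $\lambda_1+\dots+\lambda_j\ge0$, and it equals $2n$ if $j=2n$.

**Theorem 1.3.** *Assume (A1), and let $\rho_t$ be a steady state. Suppose that $\nu_h\to\nu$ weakly along a sequence $h\to0$. Then $\nu$ is an $F$-invariant probability measure on $\mathcal A$, and along this sequence*
$$S(\rho_0)\le\Big(\frac12D_{KY}(\nu)+o(1)\Big)\log\frac1h.\tag{1.9}$$

The following example shows that our hypotheses admit chaotic attractors, and that (1.9) cannot be improved.

**Example.** Every smooth periodic vector field $v=-X+w(t,X)$, with $w$ compactly supported in $X$, has the form (1.2). Indeed, the symbols $x_j+i\xi_j$ produce $-X$ and ensure (A2). Write $w=2\sum_{k=1}^{2n}c_kH_{b_k}$, where $b_k,c_k$ are compactly supported and $b_k$ is the $k$-th coordinate near the support of $w$. Then add the jump symbols $b_k+ic_k$ and take $p=\sum b_kc_k$.

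The generator is a bounded perturbation of that of the damped oscillator. It satisfies $\mathcal L^*\mathcal N\le C-\mathcal N$ for $\mathcal N=|x|^2+|hD_x|^2$. The compact convex set of states with $\operatorname{Tr}\rho\mathcal N\le C$ is therefore invariant, and a steady state exists.

For $n=1$ we may arrange that $F$ is a Plykin map [13], whose chain recurrent set consists of one chaotic hyperbolic attractor and finitely many sources. Then
$$S(\rho_0)=\frac12\Big(1+\frac{\lambda_1}{|\lambda_2|}+o(1)\Big)\log\frac1h,$$
so equality holds in (1.9). The inequality can also be strict. Adding an uncoupled and weakly damped second mode leaves $D\le2$ unchanged, but makes $D_{KY}>3$.

**Remark.** For attractors which are not uniformly hyperbolic, such as those of Hénon or Lorenz type, we prove only the upper bound (1.9). We do not compute the weights $w_i(h)$ when $q>1$. The particular model simulated in [10] has a compact phase space, and is not of the form (1.1).

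We now explain the idea of the proof. Acting on integral kernels, $h\mathcal L$ is a non-self-adjoint semiclassical operator. The real part of its principal symbol is
$$-\frac12\sum_j|\ell_j(X)-\ell_j(X')|^2,$$
which vanishes to second order on the diagonal. One thus expects a steady state to have no coherence beyond distances $|X-X'|\sim h^{1/2}$. Its eigenvalues should then be comparable to the masses of cells of that size.

In Proposition 2.1 we localize the state near $\mathcal A$. In Proposition 2.2 we prove the absence of coherence by testing the equation against $\log\rho$. It remains to find the masses of the cells, and weak convergence is too coarse for this. Proposition 2.3 passes to a classical diffusion. Proposition 2.6 then shows, by counting orbits, that sets of small SRB measure have small quantum mass on every scale $h^\delta$, $\delta<1/2$. Theorem 1.3 is proved in Section 3 by a covering argument.

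## 2. Proof of Theorem 1.1

### 2.1. Localizing the steady states

For $0\le\delta\le1/2$, let $S_\delta$ be the class of symbols with $|\partial^\alpha a|\le C_\alpha h^{-\delta|\alpha|}$. Their quantizations are uniformly bounded on $L^2$. If $a\in S_0$ and $b\in S_\delta$, the Weyl product has its usual expansion, and the remainder after the terms of order $<k$ lies in $h^{k(1-\delta)}S_\delta$. See [28, Chapter 4], and [15, Section 2.1] for this mixed form. All our estimates are uniform on bounded sets of symbols. The trace and Hilbert–Schmidt norms are denoted by $\|\cdot\|_1$ and $\|\cdot\|_2$.

Write $L_j=B_j+iC_j$ with $B_j,C_j$ symmetric. Let $\mathsf D_B=(i/h)[B,\cdot\,]$ and $A\circ B=(AB+BA)/2$. Then
$$\mathcal L^*A=\mathsf D_PA+\sum_j\big(C_j\circ\mathsf D_{B_j}A-B_j\circ\mathsf D_{C_j}A\big)+\frac h2\sum_j\big(\mathsf D_{B_j}^2+\mathsf D_{C_j}^2\big)A.\tag{2.1}$$

By (A1) and [26], there is a smooth proper function $V\ge0$ on $(\mathbb R/\mathbb Z)\times\mathbb R^{2n}$ which vanishes exactly when $X\in\varphi_t(\mathcal A)$, and satisfies $(\partial_t+v)V<0$ elsewhere. When (A2) is assumed, we multiply $V$ by a large constant so that (A2) holds on $\{V\le3\}$.

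Let $\chi$ be real, supported in $\{V<1\}$, and equal to $1$ near $\{V=0\}$. Set
$$\Theta_t=\operatorname{Op}(\chi(t,\cdot)),\qquad\sigma_t=\Theta_t\rho_t\Theta_t .$$
Multiply the symbols of $P$ and $L_j$ by a real compactly supported function equal to $1$ near $\{V\le3\}$. This gives bounded operators $\tilde P,\tilde L_j$, and a bounded generator $\tilde{\mathcal L}$. In the flow case we make all these choices independent of $t$.

**Proposition 2.1.** *Under (A1), we have $\|\rho_0-\sigma_0\|_1\to0$ and*
$$\partial_t\sigma_t=\tilde{\mathcal L}\sigma_t+E_t,\qquad\int_0^1\|E_t\|_1dt=\mathcal O(h^\infty).\tag{2.2}$$

*Proof.* We claim that
$$I(b):=\int_0^1\|\operatorname{Op}(b_t)\rho_t^{1/2}\|_2^2\,dt=\mathcal O(h^\infty),\qquad b\in C_0^\infty(\{V>0\}).\tag{2.3}$$
Suppose that $I(b)=\mathcal O(h^k)$ for all such $b$, which is true for $k=0$. Given $b$, take a real $\phi\in C_0^\infty((0,\infty))$ equal to $1$ on $V(\operatorname{supp}b)$, and put $a=\int_V^\infty\phi(s)^2ds$. Then $a\in C_0^\infty$ and $(\partial_t+v)a=c^2$, where $c\in C_0^\infty(\{V>0\})$ is real and does not vanish on $\operatorname{supp}b$. By (2.1),
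$$(\partial_t+\mathcal L^*)\operatorname{Op}(a)=\operatorname{Op}(c)^2+h\operatorname{Op}(e)+\mathcal O(h^\infty),$$
with $e\in S_0$ supported in $\operatorname{supp}c$.

Take a real $b'\in C_0^\infty(\{V>0\})$ equal to $1$ near $\operatorname{supp}c$. Then $\operatorname{Op}(e)=\operatorname{Op}(b')\operatorname{Op}(e)\operatorname{Op}(b')+\mathcal O(h^\infty)$. Integrating (1.3) over a period gives
$$I(c)\le ChI(b')+\mathcal O(h^\infty)=\mathcal O(h^{k+1}).$$
Since $c$ is elliptic on $\operatorname{supp}b$, the same bound holds for $I(b)$. This proves (2.3).

Next apply (1.3) to $\Theta_tA\Theta_t$, where $A$ is any bounded operator. Let $K=-iP-\frac12\sum L_j^*L_j$, and define $\tilde K$ likewise. We obtain the equation in (2.2), with $E_t$ a finite sum of terms $h^{-1}Z_1\rho_tZ_2^*$. Here $Z_1,Z_2$ are uniformly bounded, and at least one of them is
$$h\partial_t\Theta,\qquad\Theta K-\tilde K\Theta,\qquad\text{or}\qquad\Theta L_j-\tilde L_j\Theta .$$
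Modulo $\mathcal O(h^\infty)$, these operators have symbols supported in $\operatorname{supp}d\chi\subset\{V>0\}$. The bound on $E_t$ now follows from (2.3) and the Cauchy–Schwarz inequality.

By (1.3) and (2.1), the integrand in (2.3) is Lipschitz in $t$, uniformly in $h$. Hence it tends to $0$ at $t=0$. Apply this to $b=\psi_R-\chi$, where $\psi_R\in C_0^\infty(\mathbb R^{2n};[0,1])$ equals $1$ for $|X|\le R$. By (1.4),
$$\|(1-\operatorname{Op}(\psi_R))\rho_0^{1/2}\|_2^2\le CR^{-2}+o(1).$$
Thus $\|(1-\Theta_0)\rho_0^{1/2}\|_2\to0$, which gives the first assertion. ∎

From now on we use the truncated symbols and drop the tildes. The classical dynamics is unchanged on $\{V\le3\}$. For $a\in S_\delta$, (2.1) and the composition formula give
$$\mathcal L^*\operatorname{Op}(a)=\operatorname{Op}\Big(va+\frac h2\sum_j(H_{b_j}^2+H_{c_j}^2)a\Big)+\mathcal O_{L^2\to L^2}(h^{1-\delta}).\tag{2.4}$$
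Here we used that the even terms of the Weyl product cancel in a commutator, and the odd terms cancel in $A\circ B$.

Let $m_t$ be the Husimi measure of $\sigma_t$. Then $m_0-\nu_h\to0$ in total variation. For $f\in S_\delta$ with $\delta<1/2$,
$$\int f\,dm_t=\operatorname{Tr}(\sigma_t\operatorname{Op}(f))+\mathcal O(h^{1-2\delta}).\tag{2.5}$$
Apply (2.2) and (2.4) to the solution of $(\partial_t+v)a=0$ with final value $f$. For $t\geq 0$ in a bounded interval, we get
$$\int f\,dm_t=\int f\circ\varphi_t\,dm_0+\mathcal O(h^{1-2\delta}).\tag{2.6}$$

### 2.2. Testing the equation against the logarithm of the state

The next result bounds $\sigma_t$ by a mixture of coherent states. It rests on an estimate for the skew information of Wigner and Yanase [25].

**Proposition 2.2.** *Assume (A1) and (A2). There is $t_0=t_0(h)\in[0,1]$ such that for all $K\ge1$ and all bounded operators $A\ge0$,*
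$$\operatorname{Tr}(\sigma_{t_0}A)\le K^n\int(Ae_Z,e_Z)\,dm_{t_0}(Z)+\big(CK^{-1/2}+\mathcal O(h^\infty)\big)\|A\|.\tag{2.7}$$

*Proof.* Put $\epsilon=e^{-1/h}$, $g(s)=\log(1+s/\epsilon)$ and $\Phi(s)=\int_0^sg$. Let $u_k$ be the eigenvalues of $\sigma_t$, and let $L_{j,lk}$ be the matrix elements of $L_j$ in an orthonormal eigenbasis. By (2.2),
$$\frac d{dt}\operatorname{Tr}\Phi(\sigma_t)=\frac1h\sum_{j,k,l}|L_{j,lk}|^2u_k\big(g(u_l)-g(u_k)\big)+\operatorname{Tr}(g(\sigma_t)E_t).$$
The inequality $\log y\le2(\sqrt y-1)$ gives
$$u_k\big(g(u_l)-g(u_k)\big)\le\phi(u_l)-\phi(u_k)-\big(\sqrt{u_l+\epsilon}-\sqrt{u_k+\epsilon}\big)^2,$$
where $\phi(s)=s-\epsilon g(s)\in[0,s]$. The terms containing $\phi$ add up to
$$h^{-1}\sum_j\operatorname{Tr}\big(\phi(\sigma_t)[L_j,L_j^*]\big)=\mathcal O(1).$$
Also $\|g(\sigma_t)\|=\mathcal O(1/h)$. Integrating over a period, we obtain
$$\sum_j\int_0^1\|[L_j,R_t]\|_2^2\,dt\le Ch,\qquad R_t=(\sigma_t+\epsilon)^{1/2}-\epsilon^{1/2}.$$
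Furthermore,
$$\|R_t-\sigma_t^{1/2}\|_2^2\le\epsilon^{1/2}\operatorname{Tr}\sigma_t^{1/2}\le\epsilon^{1/2}\|\Theta_t\|_2=\mathcal O(h^\infty).$$
Hence, for some $t_0$, the self-adjoint operator $R=\sigma_{t_0}^{1/2}$ satisfies
$$\|[B_j,R]\|_2+\|[C_j,R]\|_2\le Ch^{1/2}.\tag{2.8}$$

We now replace $B_j,C_j$ by the coordinates. Let $\psi$ be real, supported in $\{V<2\}$, and equal to $1$ near $\operatorname{supp}\chi$. Put $\Psi=\operatorname{Op}(\psi(t_0,\cdot))$, so that $\|R-\Psi R\Psi\|_2=\mathcal O(h^\infty)$. By (A2),
$$\psi(X)\psi(X')(X_k-X_k')=\sum_j\Big(e_{kj}\big(b_j(X)-b_j(X')\big)+e_{kj}'\big(c_j(X)-c_j(X')\big)\Big),$$
with coefficients which are smooth and compactly supported in $(t,X,X')$. Near the diagonal this follows from Taylor's formula and the injectivity of the differential. Away from the diagonal, one of the differences is nonzero.

Left and right multiplications act on kernels as semiclassical pseudodifferential operators on $L^2(\mathbb R^{2n})$. Quantizing the last identity and using (2.8), we get
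$$\|[\operatorname{Op}(X_k),\Psi R\Psi]\|_2\le Ch^{1/2}.$$
Let $W_Y$ be the unitary phase space translation by $Y$. It is the exponential of $i/h$ times a linear combination of the $\operatorname{Op}(X_k)$, with coefficients of size $|Y|$. Consequently,
$$\|W_Y\sigma_{t_0}W_Y^*-\sigma_{t_0}\|_1\le2\|R\|_2\|W_YRW_Y^*-R\|_2\le C|Y|h^{-1/2}+\mathcal O(h^\infty).$$

Let $\gamma_s$ be the centered Gaussian density on $\mathbb R^{2n}$ with covariance $sI$. It follows that
$$\int\gamma_{h/K}(Y)W_Y\sigma_{t_0}W_Y^*dY$$
differs from $\sigma_{t_0}$ by at most $CK^{-1/2}+\mathcal O(h^\infty)$ in trace norm. Now $\gamma_{h/K}\le K^n\gamma_h$, and
$$\int\gamma_h(Y)W_Y\sigma_{t_0}W_Y^*dY=\int(\,\cdot\,,e_Z)e_Z\,dm_{t_0}(Z).$$
Indeed, the Wigner function of either side is that of $\sigma_{t_0}$ convolved with $\gamma_{h/2}*\gamma_{h/2}$. This proves (2.7). ∎

### 2.3. Passing to a classical diffusion

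The comparison in this subsection is of the kind developed in [11], [8] and [20]. The use of parabolic smoothing follows [20].

By (A2), the fields $H_{b_j},H_{c_j}$ span the tangent space on $\{V\le3\}$. Add finitely many periodic fields which vanish there and are bounded with all derivatives, so that the whole family $Y_k$ spans uniformly on $\mathbb R^{2n}$. Let $X_t$ be the diffusion with generator
$$Q=v+\frac h2\sum_kY_k^2,$$
and set $\mathcal Pf(x)=\mathbb E_xf(X_1)$. The compact set $U=\{V(0,\cdot)\le2\}$ satisfies $F(U)\subset\operatorname{int}U$. We need three standard properties.

First, $X_k=G_k\circ\dots\circ G_1(X_0)$, where the $G_k$ are independent and identically distributed random diffeomorphisms [16]. The Burkholder–Davis–Gundy, Gronwall and Sobolev inequalities give $\mathbb E\|G_k-F\|_{C^1(U)}^l\le C_lh^{l/2}$ for every $l$. Therefore
$$\mathbb P\big(\|G_k-F\|_{C^1(U)}>h^\gamma\big)=\mathcal O(h^\infty),\qquad\gamma<1/2.\tag{2.9}$$

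Second, $\mathcal P$ maps bounded sets of $L^\infty$ into bounded sets of $S_{1/2}$. Also, the bounded solution of $(\partial_t+Q)a=0$, $a(k)=f\in S_{1/2}$, is bounded in $S_{1/2}$, uniformly in $t\le k$.

Third, for $k\ge1$ the law of $X_k$ has a density bounded by $Ch^{-n}$.

To see the last two properties, substitute $X=z(t)+h^{1/2}y$, where $z(t)$ is a trajectory of $v$. On $|y|\le1$, the backward and forward equations become uniformly parabolic, with coefficients bounded in $C^\infty$. The claims follow from the maximum principle, conservation of mass, and local parabolic estimates [17].

**Proposition 2.3.** *Let $f\in S_\delta$ with $\delta<1/2$, and let $g$ be a convex combination of the functions $\mathcal P^kf$, $0\le k\le\log^3(1/h)$. Then*
$$\Big|\int f\,dm_0\Big|\le C_0\sup_U|g|+o(1),$$
*where $C_0$ is independent of $f$.*

*Proof.* Let $(\partial_t+Q)a=0$ and $a(k)=f$. The added fields contribute to $Qa$ a symbol in $S_{1/2}$ which vanishes near $\operatorname{supp}\chi$. Its quantization, composed with $\Theta_t$, is $\mathcal O(h^\infty)$. Thus (2.2) and (2.4) give
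$$\frac d{dt}\operatorname{Tr}(\sigma_t\operatorname{Op}(a(t)))=\mathcal O(h^{1/2}+\|E_t\|_1).$$
Integrating in $t$, and using periodicity and (2.5), we get
$$\int f\,dm_0=\operatorname{Tr}(\sigma_0\operatorname{Op}(\mathcal Pg))+o(1).$$
By the smoothing property, $\|\operatorname{Op}(\mathcal P(1_Ug))\|\le C\sup_U|g|$. The remaining symbol $\mathcal P(1_{U^c}g)\in S_{1/2}$ is $\mathcal O(h^\infty)$ on $U$, by (2.9). By interpolation, so are its derivatives near $\operatorname{supp}\chi(0,\cdot)$. Its contribution is therefore $\mathcal O(h^\infty)$. ∎

### 2.4. Counting orbits

Let $\Lambda$ be a basic set. Put $E^{cs}=E^s\oplus\mathbb Rv$ in the flow case, and $E^{cs}=E^s$ otherwise. For $y,y'\in\Lambda$ and an interval $I$ of integers, write
$$J_k(y)=\big|\det dF^k|_{E^u_y}\big|,\qquad d_I(y,y')=\max_{k\in I}|F^ky-F^ky'|,$$
with $J_k=1$ if $E^u=0$. An $\eta$-pseudo-orbit is a sequence satisfying $|y_{k+1}-Fy_k|\le\eta$. We collect some classical facts, for which we refer to [2], [3], [7], [13] and [23].

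**Proposition 2.4.** *There are $C,c,r_0>0$ with the following properties.*

*(i) The bundles $E^u,E^{cs}$ are Hölder continuous. For a suitable Hölder continuous inner product, $dF$ expands $E^u$ uniformly and does not expand $E^{cs}$.*

*(ii) If $\Lambda$ is not an attractor, then for each $\eta>0$ and all large $k$, every set $\mathcal E\subset\Lambda$ which is $\eta$-separated for $d_{[0,k]}$ satisfies $\sum_{y\in\mathcal E}J_k(y)^{-1}\le e^{-ck}$.*

*If $\Lambda$ is an attractor with SRB measure $\mu$, then the following also hold.*

*(iii) For $x$ near $\Lambda$, $\operatorname{dist}(F^kx,\Lambda)\le Ce^{-ck}\operatorname{dist}(x,\Lambda)$.*

*(iv) For every $\eta$-pseudo-orbit $y_0,\dots,y_N$ in $\Lambda$, there is $y\in\Lambda$ with $|F^ky-y_k|\le CN\eta$ for $0\le k\le N$.*

*(v) Let $y,y'\in\Lambda$ satisfy $d_{[0,N]}(y,y')\le2r_0$, and put $\Delta=|y-y'|+|F^Ny-F^Ny'|$. Then $J_N(y)\le CJ_N(y')$, and*
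$$|F^ky'-\varphi_\tau F^ky|\le C\Delta\big(e^{-ck}+e^{-c(N-k)}\big),\qquad0\le k\le N,$$
*for some $|\tau|\le\min(1,C\Delta)$. Outside the flow case, $\tau=0$.*

*(vi) For $y\in\Lambda$, $\mu\{y':d_{[0,N]}(y,y')<r_0/2\}\ge cJ_N(y)^{-1}$.*

Here (ii) expresses the negativity of the pressure, (iv) is shadowing, and (vi) is the Gibbs property.

For diffeomorphisms, (1.5) is the theorem of [1]. For a flow without equilibria on $\Lambda$, we argue as follows. By [19], the conditional measures on strong stable manifolds have a pointwise dimension $d_s$, which is constant by ergodicity of the flow. Also by [19], the upper pointwise dimension of $\mu$ is at most $\dim E^u+1+d_s$.

For the opposite inequality, work in a box foliated by local strong stable discs. By the SRB property and absolute continuity of the stable holonomy, the discs meeting $B(X,r)$ have total weight $\mathcal O(r^{\dim E^u+1})$. Given $\eta>0$, let $G$ be a set of nearly full measure on which the conditional measures of small $r$-balls are uniformly $\mathcal O(r^{d_s-\eta})$. Then
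$$\mu(G\cap B(X,r))=\mathcal O(r^{\dim E^u+1+d_s-\eta}),$$
and the density theorem gives (1.5).

We shall use the following perturbed form of the volume lemma of Bowen and Ruelle [3].

**Proposition 2.5.** *There is $\alpha>0$ such that the following holds for small $\eta$. Let $y_0,\dots,y_N$ be an $\eta$-pseudo-orbit in a basic set, and let $\|G_k-F\|_{C^1(U)}\le\eta$ for all $k$. Let $B$ be the set of points $x$ whose orbit $x_k=G_k\circ\dots\circ G_1(x)$ satisfies $|x_k-y_k|\le\eta$ for $0\le k\le N$. Then*
$$\operatorname{vol}B\le Ce^{CN\eta^\alpha}\prod_{k<N}J_1(y_k)^{-1}.$$

*Proof.* We may assume that $E^u\ne0$. Use the splitting $E^u\oplus E^{cs}$ at $y_k$, with the inner product in (i). On $B(y_k,\eta)$, the differential of $G_{k+1}$ is a constant block diagonal matrix, up to $\mathcal O(\eta^\alpha)$. Its unstable block $A_k$ is uniformly expanding, and its other block has norm at most $1$.

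Fix a slice of $B$ parallel to $E^u_{y_0}$. For two points of the slice, let $(u_k,u_k')$ be the difference of their orbits at time $k$. By induction,
$$|u_k'|\le|u_k|,\qquad u_{k+1}=A_ku_k+\mathcal O(\eta^\alpha)|u_k|.$$
Let $B_k$ be the set of unstable coordinates, at time $k$, of the points of the slice. The inequalities above give a map of $B_{k+1}$ onto $A_kB_k$ with Lipschitz constant $1+C\eta^\alpha$. Hence
$$|\det A_k|\operatorname{vol}B_k\le e^{C\eta^\alpha}\operatorname{vol}B_{k+1}.$$
Multiply these inequalities and integrate over the slices. The change of inner product telescopes, up to a factor $Ce^{CN\eta^\alpha}$. ∎

We now come to the main dynamical estimate. Put $\mu_*=\mu_1+\dots+\mu_q$.

**Proposition 2.6.** *Let $0\le\delta<1/2$ and $0<\theta<1$. There is $\kappa>0$ such that every family $f=f(\cdot\,;h)$ bounded in $S_\delta$, with $0\le f\le1$ and $\int f\,d\mu_*\le\kappa$, satisfies*
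$$\limsup_{h\to0}\int f\,dm_0\le2C_0\theta .$$

*Proof.* In the flow case, put
$$\bar f=\int_0^1f\circ\varphi_t\,dt,\qquad f^+=\int_{-1}^2f\circ\varphi_t\,dt.$$
Otherwise put $\bar f=f^+=f$. By (2.6), it suffices to estimate $\int\bar f\,dm_0$.

Fix $\gamma\in(\delta,1/2)$, and set
$$\varepsilon=h^\gamma,\quad M=\lceil\log(1/h)\rceil,\quad T=C_1M,\quad N=2MT,\quad T_0=2M^2.$$
The integer $C_1$ is chosen so that $e^{-cT}\le h$. Let $A=\{\bar f>\theta\}$ and $k_j=T_0+(2j-1)T$. We shall show that, uniformly in $X_0\in U$,
$$\mathbb P\big(X_{k_j}\in A\text{ for at least }\theta M\text{ of the indices }1\le j\le M\big)\to0.\tag{2.10}$$
This gives $M^{-1}\sum_j\mathcal P^{k_j}\bar f\le2\theta+o(1)$ on $U$, and the result then follows from Proposition 2.3.

By (2.9), we may restrict to the event that $\|G_k-F\|_{C^1(U)}\le\varepsilon$ for all $k\le T_0+N$. On this event, $X_k$ is an $\varepsilon$-pseudo-orbit in $U$.

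*Step 1: reaching an attractor.* Let $\Lambda$ be a basic set which is not an attractor. Fix a small $\eta$, and then a large $k$ and a maximal set $\mathcal E$ as in (ii). Choose a neighborhood $W(\Lambda)$ so small that, for small $h$, every $\varepsilon$-pseudo-orbit starting there stays within $3\eta$ of the orbit of a point of $\mathcal E$ for $k$ steps.

An orbit which remains in $W(\Lambda)$ for $lk$ steps therefore follows a $6\eta$-pseudo-orbit made of $l$ such segments. Sum the bound of Proposition 2.5 over these segments. For fixed maps $G_i$, the initial points of such orbits have volume at most
$$Ce^{Clk\eta^\alpha}e^{-clk}\le Ce^{-clk/2}.$$
The position at any positive integer time has density at most $Ch^{-n}$, and is independent of the later maps. Thus, for any fixed $c'>0$, a stay of $c'T_0$ consecutive steps in $W(\Lambda)$ before time $T_0$ has probability $\mathcal O(h^\infty)$.

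For each attractor, choose a neighborhood $W(\Lambda)$ in which (iii) holds, with $F(\overline{W(\Lambda)})\subset W(\Lambda)$. We take all these neighborhoods open, and so small that a pseudo-orbit cannot pass from one to another in a single step.

For small $h$, the number of points of a pseudo-orbit in $U$ lying outside all the $W(\Lambda)$ is bounded. Otherwise, arbitrarily fine pseudo-orbits would contain two such points arbitrarily close together, and a limit of these points would be chain recurrent.

It follows that, with probability $1-\mathcal O(h^\infty)$, the orbit enters the neighborhood of an attractor $\Lambda$ by time $T_0/2$. Applying (iii) in blocks of fixed length, we then get
$$\operatorname{dist}(X_k,\Lambda)\le C\varepsilon,\qquad T_0\le k\le T_0+N.\tag{2.11}$$

*Step 2: shadowing.* Fix an attractor $\Lambda$ with SRB measure $\mu$, and fix the maps $G_k$ with $k>T_0$. Let $B$ be the set of values of $X_{T_0}$ for which both (2.11) and the event in (2.10) occur. By the density bound, it suffices to prove that $h^{-n}\operatorname{vol}B\to0$ uniformly.

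By (iv), each orbit starting in $B$ stays within $\eta:=CN\varepsilon$ of an $F$-orbit in $\Lambda$ for $N$ steps. Among the initial points of these $F$-orbits, choose a maximal set $\mathcal Z$ which is $\eta$-separated for $d_{[0,N]}$. Since $N\eta^\alpha\to0$, Proposition 2.5 gives
$$\operatorname{vol}B\le C\sum_{z\in\mathcal Z}J_N(z)^{-1}.\tag{2.12}$$
For each $z\in\mathcal Z$, at least $\theta M$ of the points $z_j=F^{(2j-1)T}z$ lie within $\eta$ of $A$.

*Step 3: itineraries.* Let $\mathcal E\subset\Lambda$ be a maximal $r_0$-separated set for $d=d_{[-T,T]}$, and put $\omega(y)=J_{2T}(F^{-T}y)^{-1}$. The open $d$-balls of radius $r_0/2$ centered in $\mathcal E$ are disjoint. By (vi), $\sum_{y\in\mathcal E}\omega(y)\le C$.

Call $y\in\mathcal E$ *bad* if $d(y,y')\le r_0$ for some $y'\in\Lambda$ within $\eta$ of $A$. By (v), every point of the ball centered at a bad $y$ lies within $\mathcal O(\eta)$ of $\varphi_\tau(A)$, for some $\tau$ as in (v). We have $f^+>\theta$ on $\varphi_\tau(A)$, while $|\nabla f^+|=\mathcal O(h^{-\delta})$ and $\eta h^{-\delta}\to0$. Hence $f^+\ge\theta/2$ on these balls. Since $\int f^+d\mu\le3\kappa$, property (vi) gives
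$$\sum_{y\text{ bad}}\omega(y)\le C\kappa/\theta.\tag{2.13}$$

Assign to each $z\in\mathcal Z$ an itinerary $(y_1,\dots,y_M)\in\mathcal E^M$ with $d(z_j,y_j)\le r_0$. At least $\theta M$ of its entries are bad, and by (v),
$$J_N(z)^{-1}\le C^M\prod_j\omega(y_j).$$
If $z,z'$ have the same itinerary, then (v) also gives
$$d_{[0,N]}(z,z')\le C(|z-z'|+|F^Nz-F^Nz'|).$$
Each itinerary therefore belongs to at most $C\eta^{-4n}\le Ch^{-2n}$ points of $\mathcal Z$.

Combine this with (2.12), (2.13) and $h^{-1}\le e^M$. For small $\kappa$ we obtain
$$h^{-n}\operatorname{vol}B\le\big(C_2(C\kappa/\theta)^\theta\big)^M,$$
with constants independent of $f$, $\kappa$ and $\theta$. Choosing $\kappa$ so that the base is less than $1$ proves (2.10). ∎

### 2.5. Concluding the proof of Theorem 1.1

By (1.4), the measures $\nu_h$ are tight. It suffices to argue along a sequence on which $\nu_h\to\nu$.

By (2.6), $\nu$ is invariant under $F$, and under the flow in the flow case. Proposition 2.6, applied to fixed functions, shows that $\nu$ vanishes on every compact $\mu_*$-null set. Thus $\nu\ll\mu_*$, and ergodicity gives $\nu=\sum w_i\mu_i$, with $w_i=\lim w_i(h)$.

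To prove (1.6), we use Ky Fan's principle,
$$s_1+\dots+s_k=\max\{\operatorname{Tr}(\rho_0A):0\le A\le1,\ \operatorname{Tr}A\le k\}.$$
Taking $A=(2\pi h)^{-n}\int_G(\,\cdot\,,e_Z)e_Z\,dZ$, we see that
$$s_1+\dots+s_k\ge\nu_h(G)\quad\text{if}\quad\operatorname{vol}G\le k(2\pi h)^n.\tag{2.14}$$

Put $w=\sum_{D_i<2\beta}w_i$. Let $\psi_0\in C_0^\infty(\mathbb R^{2n};[0,1])$ equal $1$ near the attractors with $D_i>2\beta$, and $0$ near the others. We write $r=h^\delta$. Notice that the indicator function of any set, mollified on the scale $r$, lies in a fixed bounded subset of $S_\delta$.

*The lower bound in (1.6).* Choose $D'\in(0,2\beta)$ larger than every $D_i$ which is below $2\beta$. Then choose $\delta<1/2$ so that $\delta D'+n(1-2\delta)<\beta$. For the attractors with $D_i<2\beta$, consider the points $X\in\Lambda_i$ with $\mu_i(B(X,r/2))\ge r^{D'}$. By (1.5), these points have $\mu_i$-measure $1-o(1)$. They are covered by $\mathcal O(r^{-D'})$ balls of radius $r$.

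Let $G$ be the union of the concentric balls of radius $3r$. Take $f_1\in S_\delta$, $0\le f_1\le1$, supported in $G$ and equal to $1$ on the smaller balls. Proposition 2.6, applied to $(1-\psi_0)(1-f_1)$, gives $\nu_h(G)\ge w-o(1)$. Moreover,
$$h^{-n}\operatorname{vol}G=\mathcal O(h^{-\delta D'-n(1-2\delta)})=o(h^{-\beta}).$$
The lower bound follows from (2.14).

*The upper bound in (1.6).* Let $\Pi$ be an orthogonal projection of rank at most $h^{-\beta}$. Solve $(\partial_t+\mathcal L^*)A_t=0$, $A_1=\Pi$, backwards to the time $t_0$ of Proposition 2.2, and put $A=A_{t_0}$. This evolution is positive and unital, so $0\le A_t\le1$. Since
$$\operatorname{Tr}\mathcal L^*A_t=h^{-1}\sum_j\operatorname{Tr}(A_t[L_j,L_j^*])=\mathcal O(1)\operatorname{Tr}A_t,$$
we have $\operatorname{Tr}A\le Ch^{-\beta}$. By Proposition 2.1,
$$\operatorname{Tr}(\rho_0\Pi)=\operatorname{Tr}(\sigma_{t_0}A)+o(1).$$

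Let $\psi=\psi_0\circ\varphi_{t_0}^{-1}$ and $\Psi=\operatorname{Op}(\psi)$. Then
$$\operatorname{Tr}(\sigma_{t_0}A)^{1/2}\le\operatorname{Tr}(\sigma_{t_0}\Psi A\Psi)^{1/2}+\|(1-\Psi)\sigma_{t_0}^{1/2}\|_2 .$$
The last term tends to $w^{1/2}$, by (2.5) and (2.6). It remains to show that $\operatorname{Tr}(\sigma_{t_0}\Psi A\Psi)\to0$.

Put $u(Z)=(\Psi A\Psi e_Z,e_Z)$, so that $0\le u\le\psi^2+\mathcal O(h)$. Fix $\theta>0$, and let $\{Z_l\}$ be a maximal $h^{1/2}$-separated subset of $\{u>\theta\}$. Schur's test gives $\sum_l(\,\cdot\,,e_{Z_l})e_{Z_l}\le C$, and hence $\sum_lu(Z_l)\le Ch^{-\beta}$. Thus $\{u>\theta\}$ is covered by $\mathcal O(h^{-\beta})$ balls of radius $h^{1/2}$ centered in $\operatorname{supp}\psi$.

Choose $\delta\in(0,1/2)$ with $\delta D_i>\beta$ whenever $D_i>2\beta$. Take $f\in S_\delta$, $0\le f\le1$, equal to $1$ on these balls and supported within $3r$ of their centers. Then $f\circ\varphi_{t_0}$ is supported in $\mathcal O(h^{-\beta})$ balls of radius $Cr$, and it vanishes on the attractors with $D_i<2\beta$. By (1.5), $\int f\circ\varphi_{t_0}\,d\mu_*\to0$.

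Proposition 2.6 and (2.6) now give $\int f\,dm_{t_0}\to0$. As $\theta$ is arbitrary, $\int u\,dm_{t_0}\to0$. Apply (2.7) to $\Psi A\Psi$, and let first $h\to0$ and then $K\to\infty$. This completes the proof of (1.6).

*The entropy.* We have $s_k\le1/k$. Comparing also with the probability distribution $k^{-a}/\zeta(a)$, for any $a>1$, we get
$$\sum_ks_k\log k\le S(\rho_0)\le a\sum_ks_k\log k+\log\zeta(a).$$
The $k$-th eigenvalue of $|x|^2+|hD_x|^2$ is at least $chk^{1/n}$. Thus (1.4) gives $\sum s_kk^{1/n}\le C/h$, and so
$$\sum_{k>h^{-\beta}}s_k\le\min\big(1,Ch^{\beta/n-1}\big).\tag{2.15}$$
It follows that
$$\frac{S(\rho_0)}{\log(1/h)}=\int_0^\infty\sum_{k>h^{-\beta}}s_k\,d\beta+o(1).\tag{2.16}$$
Now (1.7) follows from (1.6) by dominated convergence, and Theorem 1.1 is proved.

The assertions of Corollary 1.2 other than (1.8) are the case $q=1$. If $\dim E^s=1$, then $D=2n-1+d_s$. By [19], the Kolmogorov–Sinai entropy of $\mu$ is $d_s|\lambda_{2n}|$. For an SRB measure it is also the sum of the positive exponents, and this gives (1.8).

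## 3. Proof of Theorem 1.3

We use only Subsection 2.1 and (2.14)–(2.16), which require neither (A2) nor (A3). The argument adapts the covering of ellipsoids in [6] and [18] to a measure which is almost invariant above the scale $h^{1/2}$.

By (1.4) and (2.6), $\nu$ is an $F$-invariant probability measure. By (A1) it is supported in $\mathcal A$. Outside a fixed ball, $m_0$ has mass $\mathcal O(h^\infty)$. Let $m$ be its normalized restriction to that ball.

Fix $0<\delta<1/2$, $\tau>0$ and $k\ge1$, and put $r=h^\delta$. Applying (2.6) to mollified indicator functions, we find that
$$m(F^{-k}G)\le m\{X:\operatorname{dist}(X,G)\le r\}+C_kh^{1-2\delta}$$
for every Borel set $G$. By Strassen's theorem [24], there are random points $X,Y$, both with law $m$, such that
$$\mathbb P(|Y-F^kX|>r)=\mathcal O(h^{1-2\delta}).\tag{3.1}$$

Let $H(s)$ be the Shannon entropy of $m$ for a grid of cubes of side $s$. Let $\alpha_i(X)$ be the singular values of $dF^k(X)$, and set
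$$\Phi_k(X)=\sum_i\log^+\big(e^{k\tau}\alpha_i(X)\big).$$
Suppose that $re^{k\tau}\le s\le\bar s$, where $\bar s$ is small depending on $k$ and $\tau$. The image under $F^k$ of the $s$-cube containing $X$ lies within $se^{-k\tau}$ of an ellipsoid with semiaxes $\sqrt{2n}\,s\,\alpha_i(X)$.

Outside the event in (3.1), this cube thus confines $Y$ to at most $C_ne^{\Phi_k(X)}$ cubes of side $se^{-k\tau}$, with $C_n$ depending only on $n$. The exceptional event adds at most $\log2+\mathcal O(h^{1-2\delta}\log(1/h))$ to the conditional entropy. Hence, for small $h$,
$$H(se^{-k\tau})\le H(s)+\int\Phi_k\,dm+C_n'.$$
Iterating from $s=\bar s$, we reach a scale $s\in[r,re^{k\tau})$ for which
$$H(s)\le\frac{\delta\log(1/h)}{k\tau}\Big(\int\Phi_k\,d\nu+C_n'+o(1)\Big)+\mathcal O(1).\tag{3.2}$$

Let $\pi_1\ge\pi_2\ge\dots$ be the $m$-measures of the cubes of side $s$, and put
$$R=\lceil s^{2n}(2\pi h)^{-n}\rceil=\mathcal O(h^{-n(1-2\delta)}).$$
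Since $m-\nu_h\to0$ in total variation, (2.14) gives
$$\sum_{j>lR}s_j\le\sum_{j>l}\pi_j+o(1),$$
uniformly in $l$. Insert this in (2.16), using (2.15) to discard $\beta>n+1$. As $\sum\pi_j\log j\le H(s)$, we obtain
$$S(\rho_0)\le H(s)+\log R+o(\log(1/h)).$$
Together with (3.2), this yields
$$\limsup\frac{S(\rho_0)}{\log(1/h)}\le\frac\delta{k\tau}\Big(\int\Phi_k\,d\nu+C_n'\Big)+n(1-2\delta).$$

By Oseledets' theorem and bounded convergence,
$$\frac1k\int\Phi_k\,d\nu\to\int\sum_i(\lambda_i+\tau)_+\,d\nu,\qquad k\to\infty.$$
Let $k\to\infty$ and $\delta\to1/2$, and take the infimum over $\tau$. This proves (1.9).
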